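\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[mathscr]{euscript}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{reminder}[theorem]{Reminder}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\KK}{\mathbb{K}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\cc}{\mathscr{C}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\la}{\longrightarrow}
\newcommand{\ov}{\overline}
\newcommand{\mmod}[1]{\text{\rm mod--}#1}
\newcommand{\proj}[1]{\text{\rm proj--}#1}

\begin{document}

\title{A regular coherent ring with nonzero negative $K$-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
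Neeman proved that an abelian category can have nonzero $\KK_{-2}$, thereby
refuting conjectures of Schlichting and of Antieau, Gepner and Heller.

We give a short proof whose main tool is Bass' exact sequence of an ideal. The
abelian category is the category of finitely presented modules over an explicit
ring, and the method yields examples in every degree $\leq-2$.
\end{abstract}

\maketitle

\tableofcontents

\setcounter{section}{-1}

\section{Introduction}
\label{S0}

Let $k$ be any field. We will write down a $k$--algebra $R$ for which the
category $\mmod R$, of finitely presented right modules, is abelian and satisfies
\[
\KK_{-2}(\mmod R)\;\cong\;\zz\,.
\]
The bounded derived category of $\mmod R$ has a bounded $t$--structure and the
same $K$--groups. Hence negative $K$--theory need not vanish on abelian
categories, contrary to
Schlichting~\cite[Conjecture~1 of Section~10]{Schlichting06}, and it need not
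vanish on stable $\infty$--categories with a bounded $t$--structure, contrary to
Antieau, Gepner and Heller~\cite[Conjecture~B]{AGH19}. That both conjectures fail,
already in degree $-2$, is the theorem of Neeman~\cite{Neeman21}. We reprove it as
Theorem~\ref{T4.2}.

Here is the argument. Put $S=k[x,y]$, and let $B=S/I$ be the coordinate ring of a
plane curve with $\KK_{-1}(B)=\zz$. Form the category $\cc$ whose objects are the
free modules $S^m$, each equipped with a filtration of $B^m$ by finite-dimensional
vector spaces. A subspace inherits a filtration, and this gives $\cc$ kernels
(Lemma~\ref{L1.3}). Therefore the ring $R$, spanned by the morphisms of $\cc$ and
a unit, is regular coherent (Proposition~\ref{P2.2}). On the other hand the
filtrations make the morphism spaces of $\cc$ finite-dimensional modulo $I$
(Lemma~\ref{L1.4}). Thus $R$ has an ideal consisting of matrices over $I$, with a
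quotient that is a union of finite-dimensional algebras. Negative $K$--theory does
not see such a quotient, and Proposition~\ref{P3.3} concludes that
\[
\KK_{-2}(R)\;\cong\;\KK_{-2}(I)\;\cong\;\KK_{-1}(B)\;\cong\;\zz\,.
\]

If the polynomial ring is replaced by a free algebra, then $B$ may be any
$k$--algebra of countable dimension. In Proposition~\ref{P4.3} we obtain in this
way a regular coherent ring $R$ with $\KK_{-n-1}(\mmod R)\cong\KK_{-n}(B)$ for
every $n\geq1$. It follows that $-1$ is the only negative degree in which the
$K$--theory of abelian categories always vanishes.

The proof in~\cite{Neeman21} puts a $t$--structure on the acyclic complexes of
vector bundles over a projective nodal curve. It compares this category with the
derived category of its heart, splits the idempotents in the unbounded homotopy
category of vector bundles, and applies the localization theorem. Ramzi, Sosnilo
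and Winges~\cite[Section~4]{RSW24} and Efimov~\cite[Section~7]{Efimov26} have since
adapted the construction to disprove the non-connective theorem of the heart, and
they too work with acyclic complexes. We need none of these steps, and our abelian
category is a different one. But we do owe to~\cite{Neeman21} the idea of playing
the nonzero $\KK_{-1}$ of a nodal curve against an additive category whose
$\KK_{-1}$ vanishes; see Remark~\ref{R1.5}.

\section{The category $\cc(S,I)$ of filtered modules}
\label{S1}

\begin{notation}
\label{N1.1}
Throughout, $k$ is a field and modules are right modules. We fix a unital
$k$--algebra $S$ of at most countable dimension and a proper two-sided ideal
$I\subset S$, and put $B=S/I$. Homomorphisms $S^m\la S^{m'}$ are identified with
matrices acting on columns, and $\ov u:B^m\la B^{m'}$ denotes the reduction of $u$
modulo $I$. We assume that
\begin{itemize}
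\item[$(*)$]
the kernel $N$ of any homomorphism $S^m\la S^{m'}$ is free of finite rank, and
satisfies $N\cap S^mI=NI$.
\end{itemize}
The case to keep in mind is that of a principal ideal in $S=k[x,y]$, for which
$(*)$ will be checked in Example~\ref{E4.1}.
\end{notation}

\begin{defin}
\label{D1.2}
An object of the category $\cc=\cc(S,I)$ is a pair $(m,F)$, where $m\geq0$ is an
integer and
\[
F_0\subset F_1\subset F_2\subset\cdots\subset B^m
\]
is a chain of finite-dimensional $k$--subspaces whose union is $B^m$. A morphism
$(m,F)\la(m',F')$ is a homomorphism $u:S^m\la S^{m'}$ such that
$\ov u(F_i)\subset F'_i$ for all $i$.
\end{defin}

No compatibility is required between $F$ and the $B$--module structure, and since
$B$ has at most countable dimension such chains exist for every $m$. The category
$\cc$ is small, $k$--linear and additive; the direct sum of $(m,F)$ and $(m',F')$
is $(m+m',F\oplus F')$.

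\begin{lemma}
\label{L1.3}
Every morphism in $\cc$ has a kernel.
\end{lemma}

\begin{proof}
Let $u:(m,F)\la(m',F')$ be a morphism. By the first half of $(*)$ there is an
injective homomorphism $v:S^r\la S^m$ whose image is the kernel of
$u:S^m\la S^{m'}$. The second half of $(*)$ says that $\ov v:B^r\la B^m$ is also
injective. Hence the subspaces $G_i=\ov v^{\,-1}(F_i)$ are finite-dimensional.
They form a chain with union $B^r$, so $v:(r,G)\la(m,F)$ is a morphism of $\cc$,
and $uv=0$.

Suppose $w:(l,E)\la(m,F)$ satisfies $uw=0$. Then $w=vw'$ for a unique homomorphism
$w':S^l\la S^r$. From $\ov v\,\ov{w'}(E_i)=\ov w(E_i)\subset F_i$ we get
$\ov{w'}(E_i)\subset G_i$, which makes $w'$ a morphism of $\cc$.
\end{proof}

\begin{lemma}
\label{L1.4}
Let $X=(m,F)$ and $X'=(m',F')$ be objects of $\cc$. Every $m'\times m$ matrix with
entries in $I$ belongs to $\cc(X,X')$, and these matrices form a subspace of
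finite codimension.
\end{lemma}

\begin{proof}
The matrices in question are those with $\ov u=0$, and they certainly respect the
filtrations. Now choose $i$ so that $F_i$ contains the standard basis of $B^m$.
For any $u\in\cc(X,X')$ the $m$ columns of $\ov u$ lie in $F'_i$. Therefore the
codimension is at most $m\cdot\dim_kF'_i$.
\end{proof}

\begin{remark}
\label{R1.5}
When $B$ is the coordinate ring of an affine curve, one source of filtrations is
to extend $B^m$ to a vector bundle on a projective completion, and filter the
sections by their order of pole at infinity. Lemma~\ref{L1.4} then reflects the
finite-dimensionality of the space of maps between two such bundles. It takes over
the role of~\cite[Section~4]{Neeman21}, which is devoted to the vanishing of
$\KK_{-1}$ for vector bundles on a projective nodal curve, with the split exact
structure. Artinian endomorphism rings have already been put to use in this circle
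of ideas by Efimov~\cite[Lemma~7.2]{Efimov26}.
\end{remark}

\section{The coherent ring $R(S,I)$}
\label{S2}

\begin{construction}
\label{C2.1}
Let
\[
\Lambda\;=\;\bigoplus_{X,Y\in\cc}\cc(X,Y)\,.
\]
This is a $k$--algebra without unit: the product of two morphisms is their
composite if that is defined, and is zero otherwise. We let
$R=R(S,I)=k\oplus\Lambda$ be the result of adjoining a unit. The identity
morphisms of the objects $X$ give orthogonal idempotents $e_X\in R$.

It helps to view $\Lambda$ as a ring of matrices. Let $T$ be the set of pairs
$(X,j)$, with $X=(m,F)$ an object of $\cc$ and $1\leq j\leq m$. For any ring $A$
write $M_T(A)$ for the ring of $T\times T$ matrices over $A$ with only finitely
many nonzero entries. Then $\Lambda$ is the subring of $M_T(S)$ consisting of the
matrices whose $(Y,X)$--block is a morphism $X\la Y$, for all $X$ and $Y$. By
Lemma~\ref{L1.4} it contains
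\[
J\;=\;M_T(I)\,.
\]
Being an ideal of $M_T(S)$, this is an ideal of $\Lambda$ and hence of $R$.
\end{construction}

\begin{prop}
\label{P2.2}
The kernel of any homomorphism $a:R^p\la R^q$ is finitely generated and
projective. Consequently the category $\mmod R$ is abelian, and each of its
objects has a resolution of length $\leq2$ by finitely generated projective
modules.
\end{prop}

\begin{proof}
For $Z\in\cc$ consider the finitely generated projective module
\[
h(Z)\;=\;e_ZR\;=\;\bigoplus_{Y\in\cc}\cc(Y,Z)\,.
\]
The last description shows that $h$ is an additive functor which preserves
kernels.

The matrix $a$ involves only finitely many objects of $\cc$. Thus there are
distinct objects $X_1,\ldots,X_s$ such that, with $e=e_{X_1}+\cdots+e_{X_s}$, every
entry of $a$ has the form $c+\lambda$ with $c\in k$ and $\lambda\in e\Lambda e$.
Left multiplication by $c+\lambda$ preserves both summands of $R=eR\oplus(1-e)R$.
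On the first it agrees with multiplication by $ce+\lambda\in e\Lambda e$, and on
the second with multiplication by $c$. Hence $a$ is the direct sum of two maps
\[
a':(eR)^p\la(eR)^q\,,\qquad\qquad
a'':\big((1-e)R\big)^p\la\big((1-e)R\big)^q\,.
\]
The map $a''$ is given by a matrix over the field $k$, so its kernel is a finite
direct sum of copies of $(1-e)R$. As for $a'$, put $Z=X_1\oplus\cdots\oplus X_s$.
Then $eR\cong h(Z)$ and $e\Lambda e\cong\cc(Z,Z)$, and these isomorphisms identify
$a'$ with $h(u)$ for a morphism $u:Z^p\la Z^q$ of $\cc$. By Lemma~\ref{L1.3} the
morphism $u$ has a kernel $W$, and the kernel of $a'$ is $h(W)$. This proves the
first assertion.

Taking $q=1$ we see that finitely generated right ideals are finitely presented.
That is, $R$ is right coherent, and so $\mmod R$ is an abelian subcategory of the
category of all modules. Finally, an object $M\in\mmod R$ is the cokernel of some
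$a$, and has the resolution $0\to\ker(a)\to R^p\to R^q\to M\to0$.
\end{proof}

\begin{remark}
\label{R2.3}
Proposition~\ref{P2.2} is the ring-theoretic form of an old observation: the
finitely presented functors on an additive category with kernels form an abelian
category of global dimension $\leq2$. See Auslander~\cite{Auslander66} and
Freyd~\cite{Freyd66}. The ring $\Lambda$ is the functor ring of $\cc$, a device
going back to Gabriel~\cite{Gabriel62}.
\end{remark}

\section{The computation of the negative $K$--groups}
\label{S3}

\begin{reminder}
\label{R3.1}
Bass' groups $\KK_n(A)$, for $n\leq0$, are defined for all rings $A$, with or
without unit. We will use the classical facts below, for which see
Bass~\cite[Chapter~XII]{Bass68}, Weibel~\cite[Section~III.4]{Weibel13} or
Corti\~nas~\cite[Section~2, especially Proposition~2.5.2]{Cortinas11}.
\begin{enumerate}[\upshape(i)]
\item
For any two-sided ideal $H\subset A$ and any $n\leq0$ there is a natural exact
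sequence
\[
\KK_n(A)\la\KK_n(A/H)\la\KK_{n-1}(H)\la\KK_{n-1}(A)\la\KK_{n-1}(A/H)\,.
\]
Here $\KK_{n-1}(H)$ depends only on the ring $H$, and not on $A$.
\item
The functors $\KK_n$ commute with directed unions, and take the corner embedding
$A\la M_r(A)$ to an isomorphism. It follows that
$\KK_n\big(M_T(A)\big)\cong\KK_n(A)$ for any nonempty set $T$.
\item
The negative $K$--groups of a regular noetherian ring vanish, and they are
unchanged for any ring on dividing by a nilpotent ideal. Since a
finite-dimensional unital $k$--algebra is semisimple modulo its nilpotent radical,
it has no negative $K$--theory.
\end{enumerate}
\end{reminder}

\begin{reminder}
\label{R3.2}
The negative $K$--groups of an exact category are defined by
Schlichting~\cite{Schlichting06} in terms of its bounded complexes. An exact
functor which induces an equivalence of bounded derived categories induces an
isomorphism on these groups. For the category $\proj A$, of finitely generated
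projective modules over a unital ring $A$, they agree with Bass' groups of $A$; see
\cite[Theorem~5]{Schlichting06}.

For the ring $R$ of Construction~\ref{C2.1}, the finite resolutions of
Proposition~\ref{P2.2} make $\D^b(\proj R)\la\D^b(\mmod R)$ an equivalence. Thus
$\KK_n(\mmod R)\cong\KK_n(R)$ for all $n<0$.
\end{reminder}

\begin{prop}
\label{P3.3}
Let $S$, $I$ and $B$ be as in Notation~\ref{N1.1}, and suppose that the negative
$K$--groups of $S$ vanish. With $R=R(S,I)$ we have, for every $n\geq1$,
\[
\KK_{-n-1}(\mmod R)\;\cong\;\KK_{-n-1}(R)\;\cong\;\KK_{-n}(B)\,.
\]
\end{prop}

\begin{proof}
The first isomorphism is Reminder~\ref{R3.2}. For the second, observe that $R$ is
the directed union of the unital subalgebras
$k\oplus\bigoplus_{X,Y\in\Phi}\cc(X,Y)$, with $\Phi$ running over the finite sets
of objects of $\cc$. By Lemma~\ref{L1.4} each of these has a finite-dimensional
image in $R/J$. Reminder~\ref{R3.1}(ii) and (iii) show that the negative
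$K$--groups of $R/J$ vanish.

The exact sequence of Reminder~\ref{R3.1}(i), applied first to $J\subset R$ and
then to $I\subset S$, now gives
\[
\KK_{-n-1}(R)\cong\KK_{-n-1}(J)\qquad\text{and}\qquad
\KK_{-n-1}(I)\cong\KK_{-n}(B)\,.
\]
And $\KK_{-n-1}(J)\cong\KK_{-n-1}(I)$, because $J=M_T(I)$.
\end{proof}

\begin{remark}
\label{R3.4}
Schlichting~\cite[Theorem~6]{Schlichting06} proved that $\KK_{-1}$ of an abelian
category is always zero, so the argument must break down for $n=0$. It does so
because $\KK_0(R/J)$ is large. An idempotent matrix $p$ over $B$ preserves the
filtration $pF_i+(1-p)F_i$, whatever $F$ we start with, and therefore defines an
idempotent in $R/J$. The resulting classes kill all of $\KK_{-1}(J)$.
\end{remark}

\section{The counterexample}
\label{S4}

It remains to supply a pair $(S,I)$.

\begin{example}
\label{E4.1}
Let $S=k[x,y]$, put $g=x(x-1)$ and $f=y(y-g)$, and let $I=fS$. The curve $f=0$ is
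the union of a line and a parabola meeting in two points.

First we check $(*)$. The kernel $N$ of a homomorphism $u:S^m\la S^{m'}$ is a
second syzygy over a noetherian ring of global dimension $2$. It is therefore
finitely generated and projective, and such modules over $k[x,y]$ are free by
Seshadri~\cite{Seshadri58}. If $z\in S^m$ and $zf\in N$, then $u(z)f=0$ and hence
$z\in N$. Thus $N\cap S^mI=NI$.

Next we recall the standard computation of $\KK_{-1}(B)$. The ring $B$ is a free
$k[x]$--module with basis $\{1,y\}$, and $y^2=gy$. Hence $yB=y\,k[x]$, and the
substitution $y\mapsto g$ is an isomorphism of rings $yB\cong g\,k[x]$. The
quotient map $B\la B/yB=k[x]$ is split and $\KK_{-1}\big(k[x]\big)=0$, so
Reminder~\ref{R3.1}(i) gives
\[
\KK_{-1}(B)\;\cong\;\KK_{-1}(yB)\;\cong\;\KK_{-1}\big(g\,k[x]\big)\,.
\]
Since $k[x]/g\,k[x]\cong k\times k$, we also have an exact sequence
\[
\KK_0\big(k[x]\big)\la\KK_0(k\times k)\la\KK_{-1}\big(g\,k[x]\big)\la0\,,
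\]
in which the first map is the diagonal $\zz\la\zz^2$. Therefore
$\KK_{-1}(B)\cong\zz$.
\end{example}

\begin{theorem}
\label{T4.2}
Over any field $k$ there is an essentially small, $k$--linear abelian category
with $\KK_{-2}\cong\zz$. There is also a small stable $\infty$--category, with a
bounded $t$--structure, for which $\KK_{-2}\cong\zz$. In particular Conjectures~A
and~B of~\cite{AGH19}, the first of which is Schlichting's, are false.
\end{theorem}

\begin{proof}
Let $R=R(S,I)$, with $S$ and $I$ as in Example~\ref{E4.1}. The category $\mmod R$
is abelian by Proposition~\ref{P2.2}. As $S$ is regular noetherian,
Proposition~\ref{P3.3} applies and gives
$\KK_{-2}(\mmod R)\cong\KK_{-1}(B)\cong\zz$. For the second assertion take the
bounded derived $\infty$--category of $\mmod R$ with its standard $t$--structure;
its $K$--groups are those of $\mmod R$.
\end{proof}

This completes the proof of Neeman's theorem. To reach the lower degrees we only
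have to change $S$.

\begin{prop}
\label{P4.3}
Let $B$ be any nonzero unital $k$--algebra of at most countable dimension. There
is a right coherent $k$--algebra $R$, whose finitely presented modules have
projective dimension $\leq2$, such that
\[
\KK_{-n-1}(\mmod R)\;\cong\;\KK_{-n-1}(R)\;\cong\;\KK_{-n}(B)
\qquad\text{for all }n\geq1\,.
\]
\end{prop}

\begin{proof}
Write $B=S/I$, where $S=k\langle x_1,x_2,\ldots\rangle$ is a free associative
algebra. Submodules of free $S$--modules are free; see
Cohn~\cite[Chapter~2]{Cohn06}. Hence a homomorphism $S^m\la S^{m'}$ has a free
image, and its kernel $N$ is a free direct summand of $S^m$. Both halves of $(*)$
follow.

A theorem of Gersten~\cite{Gersten74} says that
$\KK_0(A)\la\KK_0\big(A\langle x_1,x_2,\ldots\rangle\big)$ is an isomorphism
whenever $A$ is regular noetherian. Take $A=k[t_1^{\pm1},\ldots,t_n^{\pm1}]$. By
Bass' definition, $\KK_{-n}$ of a unital ring is naturally a quotient of $\KK_0$
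of its Laurent polynomial ring in $n$ variables. So $\KK_{-n}(k)\la\KK_{-n}(S)$ is
surjective, and $\KK_{-n}(S)=0$ for all $n\geq1$. Now apply
Propositions~\ref{P2.2} and~\ref{P3.3}.
\end{proof}

\begin{example}
\label{E4.4}
Let $B_1$ be the ring $B$ of Example~\ref{E4.1}. Given $B_n$, write it as $S/I_n$
with $S$ free on countably many generators, and put $B_{n+1}=k\oplus I_n$. This
algebra again has countable dimension, and Reminder~\ref{R3.1}(i) gives
\[
\KK_{-n-1}(B_{n+1})\;\cong\;\KK_{-n-1}(I_n)\;\cong\;\KK_{-n}(B_n)\,.
\]
By induction $\KK_{-n}(B_n)\cong\zz$ for all $n\geq1$. Proposition~\ref{P4.3} turns
$B_n$ into a ring $R_n$ with $\KK_{-n-1}(\mmod{R_n})\cong\zz$. Each $\mmod{R_n}$ is
a retract, by exact functors, of the abelian category
$\bigoplus_{n\geq1}\mmod{R_n}$. This single category therefore has nonzero
$K$--theory in every degree $\leq-2$.
\end{example}

\begin{remark}
\label{R4.5}
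The negative $K$--groups of a regular coherent ring are known to vanish if all the
polynomial rings over it are also regular coherent; see
\cite[Section~3.5]{AGH19} and Bartels and
L\"uck~\cite[Theorem~11.1]{Bartels-Lueck20}. The rings above show that the
assumption on polynomial rings cannot be omitted. We are not aware of an earlier
example to this effect.
\end{remark}

\end{document}
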